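\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathop{\bf E}\nolimits}
\newcommand\one{\mathbf{1}}
\newcommand\tup[1]{\langle #1 \rangle}
\newcommand\norm[1]{\| #1 \|}
\newcommand\Err{\mathrm{Err}}
\newcommand\Cl{\mathrm{Cl}}
\newcommand\Va{\mathrm{Va}}

\title{Super-Constant Hardness For Boolean Unique Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic reduction from \textsc{3Sat} to Boolean unique games with gap $1-\delta$ vs.~$1-C\delta$. It runs in time $n^{O(K)}\cdot 2^{2^{O(K)}}$ for $K=C^{10+o(1)}$, and $C$ may grow with $n$. Hence, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$, \textsc{Min-UnCut}, \textsc{Multicut} and non-uniform \textsc{Sparsest-Cut} cannot be approximated within $(\log\log N)^{c}$ for any $c<1/10$. Eldan and Moshkovitz obtained every constant $C$ under a conjecture, and recent work of OpenAI obtains every constant $C$ unconditionally.

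Our only complexity-theoretic input is the basic PCP Theorem. The reduction rotates the label of a clause continuously into the value of a variable. Its analysis rests on a geometric theorem: a unit vector in a certain $K$-fold tensor product can be undecided between two values in only a few of the $K$ coordinates.
\end{abstract}

\section{Introduction}

\subsection{Boolean Unique Games}

Khot's Unique Games Conjecture~\cite{Khot} concerns constraints on pairs of variables in which the value of either variable determines the value of the other. This paper is about the smallest alphabet.

\begin{definition}[\textsc{Boolean Unique Game}]
The input is a list of equations of the form $x=y$ or $x=-y$, possibly with repetitions, over variables that take values in $\{\pm1\}$. The {\em value} of the game is the largest fraction of the equations that one assignment satisfies.
\end{definition}

Minimizing the number of violated equations is equivalent to \textsc{Min-UnCut}, the problem of deleting the fewest edges that make a graph bipartite. On a game of value $1-\delta$, the Goemans--Williamson algorithm~\cite{GW} satisfies a $1-O(\sqrt\delta)$ fraction of the equations. On instances of size $N$, the best known approximation ratio for \textsc{Min-UnCut} is $O(\sqrt{\log N})$~\cite{ACMM}.

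For a long time, NP-hardness of distinguishing value $1-\delta$ from value $1-C\delta$ was known only for small constants $C$; see~\cite{HHMOW,Mar}. Hardness for every constant $C$ follows from the Unique Games Conjecture~\cite{KKMO}, and Khot and Moshkovitz~\cite{KM} proposed a candidate reduction for it. Eldan and Moshkovitz~\cite{EM} named the statement the {\em Boolean Unique Games Conjecture}. Their main theorem derives it from the conjectured hardness of a non-unique game, Subspaces Near-Intersection.

Manuscripts of OpenAI from September 2026 settle the constant regime. They prove the Unique Games Conjecture~\cite{OAI-UG}, and they give direct proofs of optimal hardness for \textsc{Max-Cut}~\cite{OAI-MC} and of hardness within every constant factor for \textsc{Min-UnCut}~\cite{OAI-UnCut} and uniform \textsc{Sparsest-Cut}~\cite{OAI-SC}. In these theorems the gap is fixed before the input, and the dependence of the running time on the gap is left unspecified. One can let the parameters of such a proof grow slowly with the input, but the resulting factor depends on how large they are. For~\cite{OAI-UG}, the exponent of the reduction is reported to be of tower type~\cite{Xie}.

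To our knowledge, the only explicit growing hardness factors for these undirected cut problems are conditional on a {\em quantitative strengthening} of the Unique Games Conjecture, which~\cite{OAI-UG} does not supply. Under such a strengthening, Chawla et al.~\cite{CKKRS} obtain the factor $\Omega(\sqrt{\log\log N})$; see also Khot and Vishnoi~\cite{KV}.

\subsection{This Work}

We give a reduction whose cost is explicit in the gap, and small enough to yield a power of $\log\log N$ under a standard assumption.

\begin{theorem}[Main Theorem]\label{t:main}
There are an absolute constant $K_0$ and a deterministic algorithm with the following behavior. It receives a \textsc{3Sat} formula of size $n$ and an integer $K\geq K_0$, and runs in time $n^{O(K)}\cdot 2^{2^{O(K)}}$. It outputs a Boolean unique game and a rational number $\delta=2^{-\Theta(K)}$ that depends only on $K$. For
$$C=\frac{K^{1/10}}{(\ln K)^2},$$
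the game satisfies:
\begin{itemize}
\item {\em Completeness:} If the formula is satisfiable, the value is at least $1-\delta$.
\item {\em Soundness:} If the formula is unsatisfiable, the value is less than $1-C\delta$.
\end{itemize}
\end{theorem}

Adding equations $x=x$ decreases $\delta$ at will and keeps $C$. Constant $K$ therefore recovers the hardness of every constant factor. The new consequences come from the bound on the running time.

\begin{corollary}\label{c:loglog}
Let $0<c<1/10$. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$, no polynomial-time algorithm finds a solution within a factor $(\log\log N)^c$ of the optimum, on instances of size $N$, for any of the following: \textsc{Min-UnCut} on simple unweighted graphs, \textsc{Min-2CNF-Deletion}, \textsc{Multicut}, and non-uniform \textsc{Sparsest-Cut}.
\end{corollary}

\begin{corollary}\label{c:eth}
Assume the Exponential Time Hypothesis. For every large constant $C$ there is $\varepsilon=C^{-10-o(1)}$ such that \textsc{Min-UnCut} cannot be approximated within a factor $C$ in time $2^{N^{\varepsilon}}$.
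\end{corollary}

The proof does not use parallel repetition, Grassmann expansion, Subspaces Near-Intersection, or any theorem of~\cite{OAI-UG,OAI-MC,OAI-UnCut,OAI-SC}. Since our $\delta$ is exponentially small in a power of $C$, it does not give the gap $1-\delta$ vs.~$1-\Omega(\sqrt\delta)$ that those works provide for constant $\delta$.

\subsection{Main Ideas}\label{s:ideas}

This subsection is informal. We first list what we take from earlier work.
\begin{enumerate}
\item The proof tables are folded long codes~\cite{BGS}. We query them at the signs of a Gaussian vector with a little independent noise in each entry, we include a test that changes a single entry, and we differentiate the smoothed answer. This combination is taken from the \textsc{Min-UnCut} reduction of OpenAI~\cite{OAI-UnCut}, which is the closest earlier work.
\item An honest answer is a half-space in the Gaussian randomness, as in~\cite{EM}, which builds on~\cite{KM}. Following~\cite{EM}, we study low degree parts of the answers, and use hypercontractivity to turn disagreement probability $\mu$ into Euclidean distance $\tilde O(\mu)$ rather than $\sqrt\mu$.
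\end{enumerate}
In~\cite{OAI-UnCut} the Gaussian vector is built from arrays of random affine functions, and labels are extracted by Fourier analysis and fed to a repeated game with hints. We use a different Gaussian vector and a different decoding, and these are responsible for the new bounds.

The verifier looks at $K$ clauses at once. To each clause it attaches one of its variables and an {\em angle}. A label of the clause is encoded by a unit vector that turns with the angle. At angle $0$ the vector records the label, and at angle $\pi/2$ it records only the value of the variable. We dilute this vector with a fixed direction, so that the label accounts for a $1/k$ fraction of the squared length, where $1\ll k\ll K$. A tuple of $K$ labels is encoded by the tensor product of the $K$ vectors. Perturbing all the angles by about $\eta$ moves an honest encoding by about $\eta\sqrt{K/k}$.

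When the formula is far from satisfiable, a cheating proof must change its mind on a constant fraction of the paths from a clause to a variable. It has two natural ways to do so.
\begin{itemize}
\item {\em Abruptly.} It partitions the $K$-dimensional space of angles into cells and uses one label in each cell. As in the foam problem behind the counterexample to strong parallel repetition~\cite{FKO,Raz,KORW}, the perturbation then leaves a cell with probability at least about $\eta\sqrt K$. This is $\sqrt k$ times the honest cost.
\item {\em Gradually.} It passes through mixtures of two values. We show that only about $k$ coordinates can be mixed at a time. Each coordinate must then complete its change within a $k/K$ fraction of its path, and the vector moves by about $\eta K/k$. This is $\sqrt{K/k}$ times the honest cost.
\end{itemize}
The actual proof does not split into cases. One application of the Cauchy--Schwarz inequality, in Lemma~\ref{l:error}, handles all strategies.

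\subsection{Few Ambiguous Coordinates}\label{s:amb-intro}

The following theorem is the precise form of the limit on mixing. Think of $z_j^b$ as a detector for the value $b$ in coordinate $j$.

\begin{theorem}[Few ambiguous coordinates]\label{t:amb}
Let $K\geq3$, $k\geq2$, $\kappa>0$, and let $H$ be a Euclidean space. For each $j\in[K]$ let $V_j$ be a nonempty set of unit vectors in $H$, partitioned into classes $V_j^0,V_j^1$, and let $z_j^0,z_j^1\in H$ have norm at most $\sqrt2$. Assume:
\begin{enumerate}
\item All inner products within $V_j$ are nonnegative, and those between the two classes are at most $1-1/k$.
\item $\tup{z_j^b,v}=k^{-1/2}$ for $v\in V_j^b$, and $\tup{z_j^b,v}=0$ for $v\in V_j^{1-b}$.
\end{enumerate}
Let $G\in H^{\otimes K}$ with $\norm G\leq1$. Call $j$ {\em ambiguous} if there are $v_m\in V_m$, $m\neq j$, such that
$$\sqrt k\,\bigl|\tup{G,\;v_1\otimes\cdots\otimes v_{j-1}\otimes z_j^b\otimes v_{j+1}\otimes\cdots\otimes v_K}\bigr|\geq\kappa\qquad\text{for both }b=0,1.$$
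Then at most $18k\ln K/\kappa^2$ coordinates are ambiguous.
\end{theorem}

The vectors $v_m$ may be chosen differently for each $j$. This freedom is what our decoder needs, and it is the difficulty in the proof, which appears in Section~\ref{s:amb}.

\subsection{The Road Ahead}

Three questions remain. First, the $K$ independent clauses cost $n^{O(K)}$, so we do not obtain a super-constant factor assuming only $\mathrm{P}\neq\mathrm{NP}$. Second, a factor $(\log N)^{\Omega(1)}$ along these lines would need a replacement for our tables, which have $2^{3^K}$ entries. Third, the informal calculation above suggests the exponent $1/4$ in place of $1/10$. We lose by following a single label whose correlation with the proof is only about $1/C$.

\section{Preliminaries}\label{s:prelim}

Throughout, $K$ exceeds a large absolute constant, $\Lambda=\ln K$, and $O(\cdot),\Omega(\cdot)$ hide absolute constants. A {\em Gaussian} vector is a standard one, $\norm\cdot$ is the Euclidean norm, and $\sign(0)=1$.

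\subsection{One-in-Three Satisfiability}

A \textsc{One-in-Three} clause is an ordered triple of literals. It is satisfied when exactly one of the three is true.

\begin{lemma}\label{l:pcp}
There are a constant $\gamma>0$ and a polynomial-time reduction from \textsc{3Sat} to \textsc{One-in-Three} that maps satisfiable formulas to satisfiable instances, and unsatisfiable formulas to instances where every assignment violates at least a $\gamma$ fraction of the clauses.
\end{lemma}
\begin{proof}
The PCP Theorem~\cite{AS,ALMSS} is the same statement with \textsc{3Sat} as the target problem. Apply to its output the standard gadget for \textsc{One-in-Three} (cf.~\cite{Schaefer}). It replaces $x\vee y\vee z$ by $(\neg x,w_1,w_2)$, $(w_2,y,w_3)$, $(w_3,w_4,\neg z)$, with fresh variables $w_i$. These three clauses can be satisfied together exactly when $x\vee y\vee z$ holds.
\end{proof}

\subsection{Hermite Polynomials}

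We use standard facts from~\cite[Chapters 9 and 11]{O}. Let $F$ be a smooth function on Gaussian space, bounded and with bounded gradient, and let $F^{=d}$ be the degree-$d$ part of its Hermite expansion. For independent Gaussian $c,g$, the operator $T_\rho F(c)=\E_gF(\rho c+\sqrt{1-\rho^2}g)$ multiplies $F^{=d}$ by $\rho^d$. The coordinates of $\nabla F^{=d}$ are of pure degree $d-1$, and $\E\norm{\nabla F^{=d}}^2=d\norm{F^{=d}}_2^2$. For $0<\tau\leq1$, integration by parts gives
\begin{equation}\label{e:parts}
\E_g\bigl[F(\sqrt{1-\tau}\,c+\sqrt\tau g)\,g\bigr]=\sqrt\tau\,\E_g\nabla F(\sqrt{1-\tau}\,c+\sqrt\tau g).
\end{equation}
Consequently,
\begin{equation}\label{e:energy}
\E_c\bigl\|\E_g\bigl[F(\sqrt{1-\tau}\,c+\sqrt\tau g)\,g\bigr]\bigr\|^2=\sum_{d\geq1}d\tau(1-\tau)^{d-1}\norm{F^{=d}}_2^2.
\end{equation}

\subsection{Some classical inequalities}

A random hyperplane separates two vectors with probability equal to their angle divided by $\pi$~\cite{GW}. Hence, for $v,v'$ of equal norm at least $1$ and Gaussian $c$,
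\begin{equation}\label{e:sign}
\Pr\bigl[\sign\tup{c,v}\neq\sign\tup{c,v'}\bigr]\leq\norm{v-v'}/2.
\end{equation}
Next is the Maurey--Pisier rotation argument~\cite{Pisier}. The point $c\cos\alpha+g\sin\alpha$ and its derivative in $\alpha$ are independent Gaussian vectors. Integrating along the arc, for $F$ as above and $\alpha>0$,
\begin{equation}\label{e:rotation}
\E\bigl|F(c)-F(c\cos\alpha+g\sin\alpha)\bigr|\leq\alpha\,\E\norm{\nabla F}.
\end{equation}
Finally, we need an averaged form of the level-$2$ inequality.

\begin{lemma}[Level-$2$ inequality]\label{l:level}
Let $h$ be a random function on Gaussian space with $|h|\leq2$. If $\E\norm h_1\leq\mu$ and $\mu\geq1/K$, then $\E\norm{h^{\leq2}}_2\leq6\Lambda\mu$.
\end{lemma}
\begin{proof}
By hypercontractivity, a polynomial $Q$ of degree at most $2$ has $\norm Q_\Lambda\leq(\Lambda-1)\norm Q_2$. By duality and H\"older's inequality,
$$\norm{h^{\leq2}}_2\leq\Lambda\norm h_{\Lambda/(\Lambda-1)}\leq2\Lambda\norm h_1^{1-1/\Lambda}.$$
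Take expectations, and use concavity and $\mu^{-1/\Lambda}\leq e$.
\end{proof}

\section{Boolean Unique Game Construction}\label{s:ug}

Fix a \textsc{One-in-Three} instance with clause set $\mathcal U$, and set
\begin{equation}\label{e:params}
C=\frac{K^{1/10}}{\Lambda^2},\qquad k=K^{2/5},\qquad\eta=\frac1K,\qquad\sigma=\eta\sqrt{\frac Kk}=K^{-7/10},\qquad\xi=3^{-K}\sigma^2.
\end{equation}
We describe a verifier with real randomness. Section~\ref{s:finish} turns it into a finite list of equations.

An {\em occurrence} is a pair $o=(u,i)$ with $u\in\mathcal U$ and $i\in[3]$, and $\ell_o$ is the $i$'th literal of $u$. A {\em label} $a\in[3]$ for $u$ claims that the $a$'th literal is the true one. Let $\ell(o,a)=\ell_o$ if $a=i$, and $\ell(o,a)=\neg\ell_o$ otherwise. This is the literal of the variable at $o$ that $a$ claims to be true.

\begin{definition}[sites and states]
A {\em site} is a pair $t=(o,\varphi)$ of an occurrence and an angle $\varphi\in\R/2\pi\mathbb Z$. A {\em state} is a tuple $s=(t_1,\ldots,t_K)$ of sites, and $U(s)\in\mathcal U^K$ is its tuple of clauses. For $x\in\R^K$, the state $s+x$ is obtained by adding $x_j$ to the $j$'th angle, for all $j$. In a {\em random} site or state, all occurrences and angles are uniform and independent.
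\end{definition}

Let $H$ be the Euclidean space with an orthonormal basis consisting of a vector $e_0$, a vector $e_{u,a}$ for each $u\in\mathcal U$ and $a\in[3]$, and a vector $e_\ell$ for each literal $\ell$. Let $L=[3]^K$. We refer to the elements of $L$ as labels too.

\begin{definition}[rotating encoding]
For a site $t=(o,\varphi)$ with $o=(u,i)$, and $a\in[3]$, define the unit vector
$$v_t(a)=\sqrt{1-1/k}\;e_0+\frac1{\sqrt k}\bigl(\cos\varphi\;e_{u,a}+\sin\varphi\;e_{\ell(o,a)}\bigr).$$
For a state $s$ and $a\in L$, let $v_s(a)=v_{t_1}(a_1)\otimes\cdots\otimes v_{t_K}(a_K)\in H^{\otimes K}$.
\end{definition}

We have $\tup{v_s(a),v_{s+x}(a)}=\prod_j\bigl(1-(1-\cos x_j)/k\bigr)\geq1-\norm x^2/(2k)$. Therefore,
\begin{equation}\label{e:slow}
\norm{v_s(a)-v_{s+x}(a)}\leq\norm x/\sqrt k.
\end{equation}
In particular, for $x=\eta\zeta$ with Gaussian $\zeta\in\R^K$, the right side has expectation at most $\sigma$.

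\begin{definition}[folded tables]
For each $U\in\mathcal U^K$ the proof contains a table $P_U:\{\pm1\}^L\to\{\pm1\}$ with $P_U(-f)=-P_U(f)$. The game has one variable for each $U$ and each pair $\{f,-f\}$.
\end{definition}

\begin{definition}[probe]
For a state $s$ and $c\in H^{\otimes K}$, let $q_{s,c}\in\R^L$ be given by $q_{s,c}(a)=\tup{c,v_s(a)}$. A {\em probe} at $(s,c)$ picks fresh Gaussian $\zeta\in\R^K$ and $\lambda\in\R^L$, and reads
$$P_{U(s)}\bigl(\sign(q_{s+\eta\zeta,c}+\sigma\lambda)\bigr),$$
where the sign is taken entrywise.
\end{definition}

The verifier is given in Figure~\ref{f:verifier}. Each of its tests compares two table entries, and so is an equation $x=\pm y$. Test $i$ has a {\em budget} $\beta_i$:
$$\beta_1=3^{-K}\xi,\qquad\beta_2=\beta_3=\beta_4=2\sigma,\qquad\beta_5=3/\sqrt k.$$
Let $\delta_0=\bigl(\sum_i1/\beta_i\bigr)^{-1}$, so that $\delta_0=2^{-\Theta(K)}$.

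\begin{figure}[ht]
\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
Pick a random state $s$, a Gaussian $c\in H^{\otimes K}$, and a uniform $j\in[K]$. Perform test $i$ with probability $\delta_0/\beta_i$.
\begin{enumerate}
\item {\em Label Test:} Pick Gaussian $\zeta,\lambda$ and a uniform $a\in L$. Let $x=q_{s+\eta\zeta,c}+\sigma\lambda$. Check that $P_{U(s)}(\sign(x))=P_{U(s)}(\sign(x+\xi\one_a))$, where $\one_a\in\R^L$ is the indicator of $a$.
\item {\em Stability Test:} Let $s'=s$.
\item {\em Clause Test:} Reset the $j$'th angle of $s$ to $0$. Obtain $s'$ from $s$ by replacing the $j$'th occurrence with a uniform occurrence in the same clause.
\item {\em Variable Test:} Reset the $j$'th angle of $s$ to $\pi/2$. Obtain $s'$ from $s$ by replacing the $j$'th occurrence with a uniform occurrence of the same variable.
\item {\em Replacement Test:} Obtain $s'$ from $s$ by replacing the $j$'th site with a random site.
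\end{enumerate}
In tests 2--5, make independent probes at $(s,c)$ and at $(s',c)$, and check that the two answers are equal.
\end{minipage}}
\caption{The verifier}\label{f:verifier}
\end{center}
\end{figure}

\subsection{Completeness}

\begin{lemma}\label{l:complete}
If the instance is satisfiable, some proof is rejected with probability at most $5\delta_0$.
\end{lemma}
\begin{proof}
Fix a satisfying assignment. Let $a(U)\in L$ list the positions of the true literals in the clauses of $U$, and set $P_U(f)=f(a(U))$. It suffices to show that test $i$ rejects with probability at most $\beta_i$.

The label test rejects only if $a=a(U(s))$ and $x(a)\in[-\xi,0)$. Since $x(a)$ is normal with variance at least $1$, this has probability at most $3^{-K}\xi$.

In the other tests, let $D=\norm{v_s(a(U(s)))-v_{s'}(a(U(s')))}$. Fix $s,s'$ and the vectors $\zeta,\zeta'$ of the two probes. The answers are the signs of the inner products of the Gaussian vector $(c,\lambda,\lambda')$ with two vectors of norm $\sqrt{1+\sigma^2}$. By~\eqref{e:slow}, the distance between these vectors, averaged over $\zeta,\zeta'$, is at most $D+2\sigma+\sqrt2\sigma$. By~\eqref{e:sign}, the answers differ with probability at most $D/2+2\sigma$.

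In test 2 we have $D=0$. The same holds in test 3, since at angle $0$ the encoding depends only on the clause and its label. It also holds in test 4, since at angle $\pi/2$ the honest encoding depends only on the true literal of the variable. In test 5 we have $D\leq2/\sqrt k$, and $\sigma\leq1/\sqrt k$.
\end{proof}

\section{Soundness}\label{s:soundness}

For the application to \textsc{Sparsest-Cut} we allow {\em fractional proofs}, whose tables are odd functions with values in $[-1,1]$. The {\em cost} of a proof is the expectation of half the absolute difference between the two entries that the verifier compares. Its {\em mass} is the expected absolute value of a probe at a random state and a Gaussian $c$. A Boolean proof has mass $1$, and its cost is its rejection probability.

\begin{theorem}[Soundness]\label{t:sound}
If every assignment violates at least a $\gamma$ fraction of the clauses, then every fractional proof of mass at least $1/3$ has cost more than $8C\delta_0$.
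\end{theorem}

Assume that a proof has mass at least $1/3$ and cost at most $8C\delta_0$. Then, for each $i$, the two entries $P,P'$ compared in test $i$ satisfy
\begin{equation}\label{e:tests}
\E|P-P'|\leq16C\beta_i.
\end{equation}

The plan is as follows. We attach to each state a barycenter in $H^{\otimes K}$. The label test shows that the barycenter often correlates with the encoding of some label. The other tests show that it moves slowly with the state. We then freeze all the sites but one, and use the correlated label to read a bit at the free site. By Theorem~\ref{t:amb}, this bit rarely changes on the way from a clause to a variable, and so the bits form a good assignment.

\subsection{Finding a Heavy Label}

For $q\in\R^L$ let $\tilde P_U(q)=\E_\lambda P_U(\sign(q+\sigma\lambda))$. This is a Gaussian convolution of a bounded function, so it is smooth with bounded derivatives. It is odd, and $|\partial_a^2\tilde P_U|\leq\sigma^{-2}\E|\lambda_a^2-1|\leq2\sigma^{-2}$. Define
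$$f_s(c)=\tilde P_{U(s)}(q_{s,c}),\qquad w(s,c)=\nabla\tilde P_{U(s)}(q_{s,c})\in\R^L,\qquad F_s(c)=\E_\zeta f_{s+\eta\zeta}(c).$$
Thus $F_s(c)$ is the mean answer of a probe at $(s,c)$, and it is odd in $c$. By the chain rule,
\begin{equation}\label{e:chain}
\nabla f_s(c)=\sum_{a\in L}w_a(s,c)\,v_s(a).
\end{equation}
Unless stated otherwise, $s$ is a random state and $c$ is Gaussian. Note that $s+\eta\zeta$ is again a random state, and that it is independent of $\zeta$.

\begin{lemma}\label{l:l1}
$\E\sum_a|w_a(s,c)|\leq17C$. Consequently, $\E\norm{\nabla F_s(c)}\leq17C$.
\end{lemma}
\begin{proof}
By Taylor's theorem, $|\tilde P_U(q+\xi\one_a)-\tilde P_U(q)|\geq\xi|\partial_a\tilde P_U(q)|-\xi^2/\sigma^2$. Apply~\eqref{e:tests} to the label test, and move the expectation over $\lambda$ inside the absolute value. This gives
$$3^{-K}\sum_a\bigl(\xi\,\E|w_a|-\xi^2/\sigma^2\bigr)\leq16C\cdot3^{-K}\xi.$$
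Hence $\E\sum_a|w_a|\leq16C+3^K\xi/\sigma^2=16C+1$. The second claim follows from~\eqref{e:chain}.
\end{proof}

For $0<\tau\leq1$ and Gaussian $g\in H^{\otimes K}$ write $c'=\sqrt{1-\tau}\,c+\sqrt\tau g$. Define the {\em barycenters}
$$G_s^\zeta(c)=\E_g\bigl[f_{s+\eta\zeta}(c')\,g\bigr],\qquad G_s(c)=\E_\zeta G_s^\zeta(c)=\E_g\bigl[F_s(c')\,g\bigr].$$
Both have norm at most $1$, by Bessel's inequality. By~\eqref{e:parts} and~\eqref{e:chain},
\begin{equation}\label{e:atoms}
G_s^\zeta(c)=\sqrt\tau\sum_{a\in L}\E_g\bigl[w_a(s+\eta\zeta,c')\bigr]\,v_{s+\eta\zeta}(a).
\end{equation}

\begin{lemma}[Norm lemma]\label{l:norm}
There are $\tau\in(0,1]$ and $p=\Theta(1/\Lambda)$ such that $\E\norm{G_s(c)}^2\geq2p$.
\end{lemma}
\begin{proof}
Let $P,P'$ be the answers in the stability test. By Jensen's inequality and~\eqref{e:tests},
$$\E|F_s(c)|\geq\E|P|-\E|P-P'|\geq1/3-32C\sigma\geq0.3.$$
Hence $\E F_s(c)^2\geq0.09$. Let $W_d=\E_s\norm{F_s^{=d}}_2^2$, and note that $W_0=0$. Set $\alpha=1/(1700C)$. By~\eqref{e:rotation}, Lemma~\ref{l:l1}, and $|F_s|\leq1$,
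$$\sum_{d\geq1}(\cos\alpha)^dW_d=\E\bigl[F_s(c)F_s(c\cos\alpha+g\sin\alpha)\bigr]\geq0.09-17C\alpha=0.08.$$
By~\eqref{e:energy}, the left side equals $\int_{1-\cos\alpha}^1\E\norm{G_s(c)}^2\,\frac{d\tau}\tau$. Since $\int_{1-\cos\alpha}^1\frac{d\tau}\tau=O(\Lambda)$, some $\tau$ is as required.
\end{proof}

Fix this $\tau$ and $p$, and set
$$\theta=\frac p{34C}=\Theta(\Lambda K^{-1/10}).$$
A label $a\in L$ is {\em heavy} at $(s,c)$ if $|\tup{G_s(c),v_s(a)}|\geq\theta$.

\begin{lemma}[Heavy label lemma]\label{l:heavy}
With probability at least $p$, there is a heavy label at $(s,c)$.
\end{lemma}
\begin{proof}
Suppose that there is none at $(s,c)$. By~\eqref{e:slow}, $|\tup{G_s(c),v_{s+\eta\zeta}(a)}|\leq\theta+\eta\norm\zeta/\sqrt k$ for all $a$ and $\zeta$. Take the inner product of~\eqref{e:atoms} with $G_s(c)$ and average over $\zeta$:
$$\norm{G_s(c)}^2\leq\E_{\zeta,g}\Bigl[\bigl(\theta+\eta\norm\zeta/\sqrt k\bigr)\sum_a|w_a(s+\eta\zeta,c')|\Bigr].$$
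The pair $(s+\eta\zeta,c')$ is distributed like $(s,c)$ and is independent of $\zeta$. So, by Lemma~\ref{l:l1}, the right side has expectation at most $17C(\theta+\sigma)\leq34C\theta=p$. Pairs with a heavy label therefore contribute at least $p$ to $\E\norm{G_s(c)}^2$. The lemma follows because $\norm{G_s(c)}\leq1$.
\end{proof}

\subsection{Consistency of Barycenters}

The averaging over $\zeta$ makes $G_s(c)$ smooth in the angles. Let $\partial_j$ denote the derivative in the $j$'th angle, and let
$$\Phi(s,c)=\Bigl(\sum_{j=1}^K\norm{\partial_jG_s(c)}^2\Bigr)^{1/2}.$$

\begin{lemma}[Consistency lemma]\label{l:consistency}
\
\begin{enumerate}
\item For $(s,s')$ drawn as in test $i\in\{3,4,5\}$, we have $\E\norm{G_s(c)-G_{s'}(c)}=O(C\Lambda\beta_i)$.
\item $\E\,\Phi(s,c)=O(C\Lambda\sqrt{K/k})=O(K^{2/5}/\Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, let $h(g)=F_s(c')-F_{s'}(c')$. This is a random function of $g$, determined by $(s,s',c)$. Since $c'$ is Gaussian, Jensen's inequality and~\eqref{e:tests} give $\E\norm h_1\leq16C\beta_i$. The coordinates of $G_s(c)-G_{s'}(c)$ are the degree-$1$ Hermite coefficients of $h$. Apply Lemma~\ref{l:level}.

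For the second item, let $h(\zeta,g)=f_{s+\eta\zeta}(c')-F_s(c')$. The stability test and Jensen's inequality give $\E\norm h_1\leq32C\sigma$. Differentiating the density of $\zeta$, and using that $F_s(c')$ does not depend on $\zeta$, we get
$$\partial_jG_s(c)=\frac1\eta\E_{\zeta,g}\bigl[f_{s+\eta\zeta}(c')\,\zeta_j\,g\bigr]=\frac1\eta\E_{\zeta,g}\bigl[h(\zeta,g)\,\zeta_j\,g\bigr].$$
The products of a coordinate of $\zeta$ and a coordinate of $g$ are orthonormal polynomials of degree $2$. Hence $\Phi(s,c)\leq\norm{h^{\leq2}}_2/\eta$. By Lemma~\ref{l:level}, $\E\,\Phi=O(C\Lambda\sigma/\eta)$, and $\sigma/\eta=\sqrt{K/k}$.
\end{proof}

\subsection{Reading One Site}

For a site $t=(o,\varphi)$ with $o=(u,i)$, define the detectors
$$z_t^1=\cos\varphi\;e_{u,i}+\sin\varphi\;e_{\ell_o},\qquad z_t^0=\cos\varphi\sum_{a\neq i}e_{u,a}+\sin\varphi\;e_{\neg\ell_o}.$$
Put $v_t(i)$ in class $1$ and the other two vectors $v_t(a)$ in class $0$. Inner products among the three vectors are at least $1-1/k$, with equality between the classes. The detector $z_t^b$ has norm at most $\sqrt2$. Its inner product is $k^{-1/2}$ with the vectors of class $b$, and $0$ with the others. So every state satisfies the hypotheses of Theorem~\ref{t:amb}.

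Write $v_s(a)[j\leftarrow z]$ for the tensor $v_s(a)$ with its $j$'th factor replaced by $z$. The {\em vote} for the bit $b$ is
$$y^b(s,c,j,a)=\sqrt k\,\bigl\langle G_s(c),\;v_s(a)[j\leftarrow z^b_{t_j}]\bigr\rangle.$$
We call $j$ {\em ambiguous at $(s,c)$} if for some $a\in L$ both votes have absolute value at least $\theta/25$. By Theorem~\ref{t:amb}, for {\em every} $(s,c)$ the number of ambiguous coordinates is at most
\begin{equation}\label{e:B}
B=18k\Lambda(25/\theta)^2=O(K^{3/5}/\Lambda).
\end{equation}
The sum of the two votes is essentially independent of the detectors:

\begin{lemma}\label{l:sum}
For all $s,c,j,a$,
$$\bigl|y^0(s,c,j,a)+y^1(s,c,j,a)-\tup{G_s(c),v_s(a)[j\leftarrow e_0]}\bigr|\leq3/\sqrt k.$$
\end{lemma}
\begin{proof}
The vector $n_t=\sqrt k(z_t^0+z_t^1)-(1-1/k)^{-1/2}e_0$ is orthogonal to $v_t(1),v_t(2),v_t(3)$. Its derivative in the angle has norm at most $\sqrt{3k}$. Let $t'$ be the $j$'th site of $s+\eta\zeta$. By~\eqref{e:atoms}, $G_s^\zeta(c)$ is orthogonal to $v_s(a)[j\leftarrow n_{t'}]$. Hence,
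$$\bigl|\tup{G_s(c),v_s(a)[j\leftarrow n_{t_j}]}\bigr|\leq\E_\zeta\norm{n_{t_j}-n_{t'}}\leq\sqrt{3k}\,\eta\leq\sqrt{3/k}.$$
It remains to note that $(1-1/k)^{-1/2}-1\leq1/k$.
\end{proof}

\subsection{Defining The Assignment}

An {\em environment} is a triple $(j,s^*,c)$, where $j\in[K]$ is uniform, $s^*$ is a random state, and $c$ is Gaussian. Given an environment, let $s(o,\varphi)$ be $s^*$ with its $j$'th site replaced by $(o,\varphi)$. Abbreviate $G(o,\varphi)=G_{s(o,\varphi)}(c)$ and $G^*=G_{s^*}(c)$. For occurrences $o,o'$ define
\begin{align*}
\Delta(o)&=\frac5{\sqrt k}+\max_{0\leq\varphi\leq\pi/2}\norm{G(o,\varphi)-G^*},\\
A(o)&=\sqrt k\int_0^{\pi/2}\one\bigl[j\text{ is ambiguous at }(s(o,\varphi),c)\bigr]\bigl(1+\norm{\partial_\varphi G(o,\varphi)}\bigr)\,d\varphi,\\
\Cl(o,o')&=\sqrt k\,\norm{G(o,0)-G(o',0)},\\
\Va(o,o')&=\sqrt k\,\norm{G(o,\pi/2)-G(o',\pi/2)}.
\end{align*}
The {\em error} of the environment is
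$$\Err=\E_o[\Delta(o)+A(o)]+\E_{o,o'}\Cl(o,o')+\E_{o,o'}\Va(o,o').$$
Here $o$ is uniform. In the second term $o'$ is a uniform occurrence in the clause of $o$, and in the third it is a uniform occurrence of the variable of $o$.

\begin{lemma}[Error lemma]\label{l:error}
Over a random environment, $\E[\Err]=O(K^{-1/10}/\Lambda)$.
\end{lemma}
\begin{proof}
For a random site $(o,\varphi)$, the state $s(o,\varphi)$ is a random state independent of $j$ and $c$, and the pair $(s^*,s(o,\varphi))$ is distributed as in the replacement test. An integral of a nonnegative function over $[0,\pi/2]$ is at most $2\pi$ times its average over the circle.

The maximum in $\Delta(o)$ is at most
$$\frac2\pi\int_0^{\pi/2}\norm{G(o,\varphi)-G^*}\,d\varphi+\int_0^{\pi/2}\norm{\partial_\varphi G(o,\varphi)}\,d\varphi.$$
Moreover, $\frac1K\sum_j\norm{\partial_jG_s(c)}\leq\Phi(s,c)/\sqrt K$. Both items of Lemma~\ref{l:consistency} now give
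$$\E\Delta(o)=O(C\Lambda/\sqrt k)=O(K^{-1/10}/\Lambda).$$

For $A(o)$ we use~\eqref{e:B} and the Cauchy--Schwarz inequality over the ambiguous coordinates:
\begin{align*}
\E A(o)&\leq\frac{2\pi\sqrt k}K\,\E_{s,c}\sum_{j\text{ ambiguous}}\bigl(1+\norm{\partial_jG_s(c)}\bigr)\leq\frac{2\pi\sqrt k}K\bigl(B+\sqrt B\,\E\,\Phi\bigr)\\
&=O\Bigl(K^{-4/5}\bigl(K^{3/5}+K^{3/10}K^{2/5}\Lambda^{-3/2}\bigr)\Bigr)=O(K^{-1/10}/\Lambda).
\end{align*}

Finally, the pairs of states in $\Cl$ and $\Va$ are distributed as in the clause test and the variable test. By Lemma~\ref{l:consistency}, these terms contribute $O(\sqrt k\,C\Lambda\sigma)=O(K^{-2/5})$.
\end{proof}

\begin{lemma}[Assignment lemma]\label{l:assignment}
Let $(j,s^*,c)$ be an environment with a heavy label at $(s^*,c)$. Then some assignment violates at most an $O(\Err/\theta)$ fraction of the clauses.
\end{lemma}
\begin{proof}
Let $a^*$ be a heavy label and $M=\tup{G^*,v_{s^*}(a^*)}$, so $|M|\geq\theta$. Write
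$$y^b(o,\varphi)=y^b(s(o,\varphi),c,j,a^*),\qquad Y(o,\varphi)=y^1(o,\varphi)/M.$$
In all these votes, the tensor factors other than the $j$'th are the same fixed unit vectors. Since $\norm{e_0-v_t(a)}\leq\sqrt{2/k}$ for all $t,a$, Lemma~\ref{l:sum} gives
\begin{equation}\label{e:total}
|y^0(o,\varphi)+y^1(o,\varphi)-M|\leq\Delta(o)\qquad\text{for }0\leq\varphi\leq\pi/2.
\end{equation}
Call $o$ {\em clean} if $\Delta(o)\leq\theta/100$ and $A(o)\leq\theta/100$.

\medskip\noindent{\em A clean occurrence carries one bit.}
Let $o$ be clean, and let $S$ be the set of $\varphi\in[0,\pi/2]$ at which $Y(o,\varphi)$ has distance at least $1/20$ from $\{0,1\}$. For $\varphi\in S$ we have $|y^1|\geq\theta/20$. By~\eqref{e:total} we also have $|y^0|\geq|M-y^1|-\theta/100\geq\theta/25$. So $j$ is ambiguous at $(s(o,\varphi),c)$ for every $\varphi\in S$.

The detector $z^1$ and its derivative in the angle are unit vectors, so $|\partial_\varphi y^1|\leq\sqrt k(1+\norm{\partial_\varphi G})$. It follows that $S$ has length at most $A(o)<\pi/2$, and that
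$$\int_S|\partial_\varphi Y(o,\varphi)|\,d\varphi\leq A(o)/\theta\leq1/100.$$
By the first fact, $Y$ is within $1/20$ of some bit $b(o)$ at some angle. To reach distance $1/10$ from $b(o)$, it would have to travel a distance of $1/20$ while $\varphi\in S$, which the second fact forbids. Hence,
\begin{equation}\label{e:bit}
|Y(o,\varphi)-b(o)|\leq1/10\qquad\text{for all }0\leq\varphi\leq\pi/2.
\end{equation}
We interpret $b(o)$ as a truth value for $\ell_o$.

\medskip\noindent{\em The bits satisfy the clauses.}
Let $o_1,o_2,o_3$ be the occurrences in a clause $u$. Suppose that they are clean, and that $\Cl(o_1,o_2)$ and $\Cl(o_1,o_3)$ are at most $\theta/100$. At angle $0$ we have $z^1_{(o_i,0)}=e_{u,i}$ and $z^0_{(o_1,0)}=e_{u,2}+e_{u,3}$. Therefore,
$$|y^1(o_2,0)+y^1(o_3,0)-y^0(o_1,0)|\leq2\theta/100.$$
With~\eqref{e:total}, this gives $|\sum_iY(o_i,0)-1|\leq3/100$. By~\eqref{e:bit}, the integer $\sum_ib(o_i)$ is within $0.33$ of $1$, so it equals $1$.

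\medskip\noindent{\em The bits agree on the variables.}
Let $o,o'$ be clean occurrences of one variable with $\Va(o,o')\leq\theta/100$. At angle $\pi/2$ the detectors of $o$ are $z^1=e_{\ell_o}$ and $z^0=e_{\neg\ell_o}$. If $\ell_{o'}=\ell_o$, then $|Y(o,\pi/2)-Y(o',\pi/2)|\leq1/100$, and~\eqref{e:bit} gives $b(o)=b(o')$. If $\ell_{o'}=\neg\ell_o$, then $|y^1(o,\pi/2)-y^0(o',\pi/2)|\leq\theta/100$. In that case~\eqref{e:total} gives $|Y(o,\pi/2)+Y(o',\pi/2)-1|\leq2/100$, and so $b(o)=1-b(o')$. In both cases $o$ and $o'$ give the variable the same value.

\medskip\noindent{\em The assignment.}
For each variable pick a uniform occurrence of it as its representative. If the representative is clean, assign the variable according to its bit, and otherwise assign it arbitrarily. Let $r(o)$ be the representative of the variable of $o$. By the two previous steps, a clause with occurrences $o_1,o_2,o_3$ is satisfied provided that:
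\begin{itemize}
\item all of $o_i$ and $r(o_i)$, $i\in[3]$, are clean; and
\item $\Cl(o_1,o_2)$, $\Cl(o_1,o_3)$ and all of $\Va(o_i,r(o_i))$ are at most $\theta/100$.
\end{itemize}
For uniform $o$, the pair $(o,r(o))$ has the distribution in the last term of $\Err$, and $r(o)$ is itself uniform. For a uniform clause, each occurrence or pair listed above has a distribution at most $9$ times the corresponding one in $\Err$. By Markov's inequality and a union bound, a uniform clause is violated with probability $O(\Err/\theta)$. Fix representatives that do at least as well as the average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sound}]
Every assignment violates at least a $\gamma$ fraction of the clauses. By Lemma~\ref{l:assignment}, every environment with a heavy label has $\Err=\Omega(\gamma\theta)$. By Lemma~\ref{l:heavy},
$$\E[\Err]=\Omega(\gamma\theta p)=\Omega(K^{-1/10}).$$
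For large $K$ this contradicts Lemma~\ref{l:error}.
\end{proof}

\section{Counting Ambiguous Coordinates}\label{s:amb}

In this section we prove Theorem~\ref{t:amb}.

\subsection{Overview of the proof}

An ambiguous coordinate $j$ supplies two tensors, one for each bit, that have inner product at least $\kappa/\sqrt k$ in absolute value with $G$. We keep one tensor for each $j$. If the kept tensors are nearly orthogonal, there can be only about $k/\kappa^2$ of them. The tensors of $j$ and $j'$ interact only if their witnesses are close and the witness of $j'$ has, in coordinate $j$, the bit that we kept for $j$. We therefore keep the bit that is in the {\em minority} among the nearby witnesses. Nearby witnesses rarely disagree, so the total interaction is small.

\subsection{Choosing the bits}

Let $J$ be the set of ambiguous coordinates, and assume that $R=|J|\geq1$. For each $j\in J$ fix witnesses $v_m^j\in V_m$ for $m\neq j$, and choose $v_j^j\in V_j$ arbitrarily. Let $x^j\in\{0,1\}^K$ list the classes of $v_1^j,\ldots,v_K^j$. For $j,j'\in J$, let $\dist(j,j')$ be the Hamming distance between $x^j$ and $x^{j'}$, and put
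$$\omega(j,j')=e^{-\dist(j,j')/(2k)},\qquad D_j=\sum_{m\in J}\omega(j,m)\geq1.$$
The triangle inequality gives the first inequality below. Exchanging $j$ and $j'$ in it and summing over $m$ gives the second:
\begin{equation}\label{e:triangle}
\omega(j,j')\,\omega(j,m)\leq\omega(j',m),\qquad\frac{\omega(j,j')}{D_j}\leq\frac1{D_{j'}}.
\end{equation}
For each $j\in J$ choose a bit $b_j$ such that
\begin{equation}\label{e:minority}
\sum_{m\in J}\omega(j,m)\,\one[x_j^m\neq b_j]\geq D_j/2.
\end{equation}

\begin{lemma}\label{l:interaction}
$\displaystyle\sum_{j,j'\in J}\omega(j,j')^2\,\one[x_j^{j'}=b_j]\leq4kR\ln K$.
\end{lemma}
\begin{proof}
By~\eqref{e:minority} and then~\eqref{e:triangle}, the sum is at most
\begin{align*}
2\sum_{j,j',m\in J}\frac{\omega(j,j')^2\,\omega(j,m)}{D_j}\,\one[x_j^{j'}\neq x_j^m]
&\leq2\sum_{j',m\in J}\frac{\omega(j',m)}{D_{j'}}\sum_{j\in J}\one[x_j^{j'}\neq x_j^m]\\
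&\leq2\sum_{j'\in J}\sum_{m\in J}\frac{\omega(j',m)}{D_{j'}}\dist(j',m).
\end{align*}
Fix $j'$. The numbers $\pi_m=\omega(j',m)/D_{j'}$ form a probability distribution on $J$. Since $D_{j'}\geq1$, we have $\dist(j',m)\leq2k\ln(1/\pi_m)$. The inner sum is thus at most $2k$ times the entropy of this distribution, and the entropy is at most $\ln K$.
\end{proof}

\subsection{Finishing the proof}

For $j\in J$ let
$$Z_j=\pm\,v_1^j\otimes\cdots\otimes v_{j-1}^j\otimes z_j^{b_j}\otimes v_{j+1}^j\otimes\cdots\otimes v_K^j,$$
with the sign chosen so that $\tup{G,Z_j}\geq\kappa/\sqrt k$. Then $\norm{Z_j}^2\leq2$.

For $j\neq j'$, the inner product $\tup{Z_j,Z_{j'}}$ is, up to sign, a product over the $K$ coordinates. Coordinate $j$ contributes $k^{-1/2}\one[x_j^{j'}=b_j]$, and coordinate $j'$ contributes $0$ or $k^{-1/2}$. Every other coordinate contributes a number in $[0,1]$, and at least $\dist(j,j')-2$ of these are at most $1-1/k$. As $k\geq2$,
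$$|\tup{Z_j,Z_{j'}}|\leq\frac4k\,\omega(j,j')^2\,\one[x_j^{j'}=b_j].$$
By Lemma~\ref{l:interaction},
$$\frac{R^2\kappa^2}k\leq\Bigl\langle G,\sum_{j\in J}Z_j\Bigr\rangle^2\leq\Bigl\|\sum_{j\in J}Z_j\Bigr\|^2\leq2R+16R\ln K\leq18R\ln K.$$
Hence $R\leq18k\ln K/\kappa^2$, which proves Theorem~\ref{t:amb}.\qed

\section{Loose Ends}\label{s:finish}

\subsection{A finite list of equations}

\begin{lemma}\label{l:finite}
On a \textsc{One-in-Three} instance of size $\poly(n)$, the pair of queries made by the verifier can be sampled within statistical distance $\delta_0$, using $O(K\log n)+2^{O(K)}$ random bits and time $\poly(n,2^K)$. The same holds for the query of a single probe at a random state and a Gaussian $c$.
\end{lemma}
\begin{proof}
The verifier makes $O(K)$ discrete choices. Each can be simulated within distance $\delta_0/K^2$ using $O(K+\log n)$ bits.

Given these choices, at most $11$ basis vectors of $H$ appear in each tensor factor, so at most $11^K$ coordinates of $c$ matter. The remaining randomness therefore consists of $2^{O(K)}$ independent real variables, each a uniform angle or a Gaussian. Write each as its inverse distribution function applied to a uniform number in $[0,1]$. Replace this number by the midpoint of its dyadic interval of length $2^{-r}$.

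Except with probability $\delta_0/4$, all the uniform numbers are at distance at least $2^{-O(K)}$ from $0$ and $1$. In that case the replacement changes each of the at most $2\cdot3^K$ numbers whose signs form the queries by at most $2^{O(K)-r}$. The arithmetic can be carried out to the same accuracy in time $\poly(2^K,r)$. Each of these numbers contains an independent summand $\sigma\lambda_a$, so it has density at most $1/\sigma$. Hence some sign is affected with probability at most $2^{O(K)-r}$. A suitable $r=O(K)$ makes this at most $\delta_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Lemma~\ref{l:pcp}, and list one equation for each random string of the sampler in Lemma~\ref{l:finite}. This takes time $n^{O(K)}2^{2^{O(K)}}$. Output a rational $\delta\in[6\delta_0,7\delta_0]$ computed from $K$.

For every fractional proof, the cost on the list differs from the cost for the verifier by at most $\delta_0$. In the satisfiable case, Lemma~\ref{l:complete} gives an assignment that violates at most a $6\delta_0\leq\delta$ fraction of the list. In the unsatisfiable case, Theorem~\ref{t:sound} shows that every assignment violates more than an $8C\delta_0-\delta_0\geq C\delta$ fraction.
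\end{proof}

The same argument gives slightly more. Let $\nu$ be the distribution on the variables of the game produced by the single-probe sampler. It can be computed by enumeration within the same time. Since $1/2-\delta_0\geq1/3$, in the unsatisfiable case
\begin{equation}\label{e:robust}
\text{every fractional proof $P$ with $\E_{x\sim\nu}|P(x)|\geq1/2$ has cost more than $C\delta$ on the list.}
\end{equation}

\subsection{Proofs of the corollaries}

The reductions in this subsection are standard; see~\cite{CKKRS,OAI-UnCut}.

\begin{proof}[Proof of Corollary~\ref{c:loglog}]
Take $K=\lfloor c_0\log\log n\rfloor$, with a constant $c_0>0$ small enough that the factor $2^{2^{O(K)}}$ is at most $n$. All the instances below have size $N\leq n^{O(\log\log n)}$, so $\log\log N=O(K)$. For large $n$, the factor $\alpha=(\log\log N)^c$ is then less than $C/4$. It suffices to show that an $\alpha$-approximation decides the formula.

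\medskip\noindent{\em \textsc{Min-UnCut} and \textsc{Min-2CNF-Deletion}.}
Replace each equation $x=-y$ by a path of length $3$, and each equation $x=y$ by a path of length $4$, with fresh internal vertices. The graph is simple, and the least number of uncut edges equals the least number of violated equations. Likewise, each equation is the conjunction of two clauses of width two, exactly one of which fails when the equation fails. Both problems thus inherit the gap $C$.

\medskip\noindent{\em \textsc{Multicut}.}
Take two vertices $x,-x$ for each variable, and make them a terminal pair. Suppose the list has $m$ equations. For each equation $x=\pm y$, add the two mirror edges $\{x,\pm y\}$ and $\{-x,\mp y\}$, each of capacity $1/(2m)$. In the satisfiable case, the set of vertices assigned $1$ is a cut of capacity at most $\delta$ that separates all the pairs.

In the unsatisfiable case, consider any edge set whose removal separates pairs of total $\nu$-measure at least $1/2$. Remove its mirror image too, which at most doubles the capacity. The mirror map permutes the remaining components. Assign $0$ to each component that it fixes, and opposite values $\pm1$ to each pair of components that it exchanges. This is a fractional proof with $\E_\nu|P|\geq1/2$, and its cost is at most the removed capacity. By~\eqref{e:robust},
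\begin{equation}\label{e:half}
\text{separating pairs of $\nu$-measure at least $1/2$ requires capacity more than $C\delta/2$.}
\end{equation}
In particular, \textsc{Multicut} has gap $C/2$.

\medskip\noindent{\em \textsc{Sparsest-Cut}.}
In the same graph, give the pair $x,-x$ demand $\nu(x)$. While the remaining demand exceeds $1/2$, run the approximation algorithm with the remaining demands, record its cut, and delete the demands that the cut separates. Each round deletes at least one pair.

In the satisfiable case, the optimal ratio in every round is at most $2\delta$. Each recorded cut then has capacity at most $2\alpha\delta$ times the demand it deletes, and the total capacity is at most $2\alpha\delta<C\delta/2$. In the unsatisfiable case, the total exceeds $C\delta/2$ by~\eqref{e:half}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:eth}]
For a large constant $C$, the choice $K=\lceil C^{10}(\ln C)^{21}\rceil$ gives a gap of at least $C$. The \textsc{Min-UnCut} instance above has size $N\leq n^{c_1K}$ for an absolute constant $c_1$ and all large $n$. With $\varepsilon=1/(2c_1K)$, a $C$-approximation in time $2^{N^\varepsilon}$ would decide \textsc{3Sat} in time $2^{O(\sqrt n)}$. By the sparsification lemma~\cite{IPZ}, this contradicts the Exponential Time Hypothesis.
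\end{proof}

\begin{thebibliography}{99}

\bibitem{ACMM} A.~Agarwal, M.~Charikar, K.~Makarychev, and Y.~Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems. In {\em STOC}, 2005.

\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. {\em J. ACM}, 45(3), 1998.

\bibitem{AS} S.~Arora and S.~Safra. Probabilistic checking of proofs: a new characterization of NP. {\em J. ACM}, 45(1), 1998.

\bibitem{BGS} M.~Bellare, O.~Goldreich, and M.~Sudan. Free bits, PCPs, and nonapproximability: towards tight results. {\em SIAM J. Comput.}, 27(3), 1998.

\bibitem{CKKRS} S.~Chawla, R.~Krauthgamer, R.~Kumar, Y.~Rabani, and D.~Sivakumar. On the hardness of approximating Multicut and Sparsest-Cut. {\em Computational Complexity}, 15(2), 2006.

\bibitem{EM} R.~Eldan and D.~Moshkovitz. Reduction from non-unique games to Boolean unique games. arXiv:2006.13073, 2020.

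\bibitem{FKO} U.~Feige, G.~Kindler, and R.~O'Donnell. Understanding parallel repetition requires understanding foams. In {\em CCC}, 2007.

\bibitem{GW} M.~Goemans and D.~Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. {\em J. ACM}, 42(6), 1995.

\bibitem{HHMOW} J.~H{\aa}stad, S.~Huang, R.~Manokaran, R.~O'Donnell, and J.~Wright. Improved NP-inapproximability for 2-variable linear equations. {\em Theory of Computing}, 13, 2017.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? {\em J. Comput. Syst. Sci.}, 63(4), 2001.

\bibitem{Khot} S.~Khot. On the power of unique 2-prover 1-round games. In {\em STOC}, 2002.

\bibitem{KKMO} S.~Khot, G.~Kindler, E.~Mossel, and R.~O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? {\em SIAM J. Comput.}, 37(1), 2007.

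\bibitem{KM} S.~Khot and D.~Moshkovitz. Candidate hard unique game. In {\em STOC}, 2016.

\bibitem{KV} S.~Khot and N.~Vishnoi. The Unique Games Conjecture, integrality gap for cut problems and embeddability of negative-type metrics into $\ell_1$. {\em J. ACM}, 62(1), 2015.

\bibitem{KORW} G.~Kindler, R.~O'Donnell, A.~Rao, and A.~Wigderson. Spherical cubes and rounding in high dimensions. In {\em FOCS}, 2008.

\bibitem{Mar} B.~Martinsson. On the NP-hardness approximation curve for Max-2Lin(2). In {\em APPROX}, 2024.

\bibitem{O} R.~O'Donnell. {\em Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OAI-UG} OpenAI. The Unique Games Theorem. Manuscript, September 2026. \texttt{github.com/openai/math}.

\bibitem{OAI-MC} OpenAI. A direct proof of optimal Max-Cut hardness. Manuscript, September 2026. \texttt{github.com/openai/math}.

\bibitem{OAI-UnCut} OpenAI. Constant-factor hardness of Min-UnCut. Manuscript, September 2026. \texttt{github.com/openai/math}.

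\bibitem{OAI-SC} OpenAI. Constant-factor hardness of uniform sparsest cut. Manuscript, September 2026. \texttt{github.com/openai/math}.

\bibitem{Pisier} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In {\em Probability and Analysis}, Lecture Notes in Mathematics 1206, 1986.

\bibitem{Raz} R.~Raz. A counterexample to strong parallel repetition. {\em SIAM J. Comput.}, 40(3), 2011.

\bibitem{Schaefer} T.~Schaefer. The complexity of satisfiability problems. In {\em STOC}, 1978.

\bibitem{Xie} Y.~Xie. What the machine invented: mining new mathematical instruments from OpenAI's October 2026 release of AI-generated mathematics. arXiv:2610.17090, 2026.

\end{thebibliography}

\end{document}
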